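\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\Ring}{\mathsf{R}}
\newcommand{\Num}{\mathsf{A}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\Str}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Fo}{\mathcal{F}}
\newcommand{\Pro}{\mathcal{P}}
\newcommand{\uf}{\mathfrak{u}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\frk}{\operatorname{frk}}
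\newcommand{\lev}{\operatorname{lev}}
\newcommand{\len}{\operatorname{length}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}
\title[Limit invariants of reductive quotient singularities]{On limit Hilbert--Kunz multiplicities and $F$-signatures of reductive quotient singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We consider the reductions modulo $p$ of the ring of invariants of a complex reductive group in an arbitrary representation. We prove that their Hilbert--Kunz multiplicities and $F$-signatures converge as $p\to\infty$, and that the limits are rational. We deduce this from the existence of a module whose Frobenius pushforward has summands independent of $p$ and multiplicities polynomial in $p$. The summands come from tilting bundles on symplectic orbifolds, obtained by quantization in characteristic $p$. The main step shows that these tilting bundles do not depend on $p$. It uses highest weights for a Hamiltonian torus action and induction over Levi subgroups.
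\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper is concerned with the dependence on $p$ of two numerical invariants of singularities, in the case of quotients by reductive groups.

\subsection{Invariants in characteristic $p$}
Let $(R,\n)$ be the local ring of a closed point on a $d$-dimensional variety over $\F:=\overline{\F}_p$, and let $I$ be an $\n$-primary ideal. Write $F$ for the Frobenius endomorphism and $\frk$ for the maximal rank of a free direct summand. The {\it Hilbert--Kunz multiplicity} \cite{Mo} and the {\it $F$-signature} \cite{SV,HuL,Tu} are
$$e_{HK}(I,R)=\lim_{e\to\infty}\frac{\len(F^e_*R/I\cdot F^e_*R)}{p^{ed}},\qquad
s(R)=\lim_{e\to\infty}\frac{\frk(F^e_*R)}{p^{ed}}.$$

\subsection{Reduction from characteristic $0$}
Now let $R$ be a finitely generated domain over $\C$, with a maximal ideal $\n$ and an $\n$-primary ideal $I$. Choose a model over a finitely generated subring $\mathsf{S}\subset\C$. Each homomorphism $\mathsf{S}\to\F$ gives a reduction $(R_\F,\n_\F,I_\F)$, whose invariants we take at $\n_\F$. They usually vary with $p$, and it is a long-standing problem to decide whether they converge, see \cite{Tr,BLM,Sm}.

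Convergence is known for toric rings and for quotients by finite groups, where the invariants are eventually constant. For Hilbert--Kunz multiplicities it is also known for two-dimensional graded rings \cite{Tr,BLM} and for diagonal hypersurfaces \cite{GM}; see \cite{CR} for recent results on hypersurfaces. Smirnov \cite{Sm} showed that it suffices to treat the term $e=1$ in the definition of $e_{HK}$.

Invariant rings of non-abelian connected groups are harder, because these groups are not linearly reductive in characteristic $p$. Raedschelders, \v{S}penko and Van den Bergh \cite{RSV} decomposed $F_*R$ for the cone over $\operatorname{Gr}(2,n)$, which is a ring of $\operatorname{SL}_2$-invariants, and Lyle \cite{Ly} computed the limit $F$-signature of this cone. For determinantal rings see \cite{HMPT}. For a general reductive quotient, Takagi and Yamaguchi \cite{TY} proved that $s(R_\F)$ is bounded away from $0$. This was extended to singularities of klt type in \cite{AA,LP}. These bounds do not give convergence.

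\subsection{Main results}
We solve the convergence problem for all reductive quotients.

\begin{Thm}\label{Thm:limit}
Let $H$ be a complex reductive group, possibly disconnected, and let $V_0$ be a finite dimensional $H$-module. Let $R=\C[V_0]^H$, let $\n\subset R$ be a maximal ideal, and let $I$ be an $\n$-primary ideal. Then there are rational numbers $e_\infty,s_\infty$, a constant $C$ and a model over some $\mathsf{S}$ such that
$$|e_{HK}(I_\F,R_\F)-e_\infty|\leqslant C/p,\qquad |s(R_\F)-s_\infty|\leqslant C/p$$
for every prime $p$ and every homomorphism $\mathsf{S}\to\F=\overline{\F}_p$.
\end{Thm}

We have $s_\infty>0$ by \cite{TY}. Both invariants are unchanged by \'etale maps. So, by Luna's slice theorem \cite{Lu1}, Theorem \ref{Thm:limit} holds at every point of a good quotient of a smooth variety by a reductive group. This covers, for example, moduli spaces of quiver representations and of semistable vector bundles on curves.

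The theorem follows from an exact statement about Frobenius pushforwards.

\begin{Thm}\label{Thm:decomp}
Let $G_0$ be a split connected reductive group over $\Q$, let $V_0$ be a $G_0$-module, and let $R=\Q[V_0]^{G_0}$. There are
\begin{itemize}
\item a finite localization $\Num$ of the ring of integers in a number field,
\item nonzero finitely generated torsion-free $R_\Num$-modules $N,N_1,\ldots,N_n$,
\item and polynomials $m_1,\ldots,m_n\in\Q[x]$
\end{itemize}
such that, for every homomorphism $\Num\to\F=\overline{\F}_p$, we have
$$F_*N_\F\cong\bigoplus_{i=1}^n N_{i,\F}^{\oplus m_i(p)}.$$
\end{Thm}

This is related to the $p$-uniformity conjecture of \cite{RSV}, which asks for a finite list containing the summands of $F_*R_\F$. We do not address that conjecture, since our $N$ is an auxiliary module. Conversely, a finite list would not by itself imply Theorem \ref{Thm:limit}: the members that occur, and their proportions, could still vary with $p$.

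\subsection{Tilting bundles}
Let $U$ be a maximal unipotent subgroup of a reductive group acting on a vector space $V$. We use a smooth open part $X$ of the Hamiltonian reduction of $T^*V$ by $U$. Its quantization in characteristic $p$ is an Azumaya algebra, which splits after a completion. The weight components $\V[\chi]$ of the splitting bundle restrict to Frobenius pushforwards on the zero section, and suitable families of them are tilting.

We lift these families from one large prime $q$ to characteristic $0$ and reduce them modulo $p\gg q$. Theorem \ref{Thm:independence} says that the result has the same summands as the family constructed in characteristic $p$. To prove it, we show that the two families define the same notion of highest weight for the torus dilating $V$. The highest weight spaces live on the fixed loci, which are varieties of the same kind for Levi subgroups. A short argument with t-structures then allows an induction.

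Several ingredients are known. Azumaya quantizations and the lifting of their splitting bundles come from \cite{BMR,BK,BFG,Ka}. The splitting argument in Section \ref{SS_splitting} is close to \cite{KT}. The weight estimates for local cohomology are Teleman's \cite{Te}, see also \cite{HL}. For flag varieties, independence of $p$ goes back to \cite{AJS,BM}. Losev \cite{Lo} filters equivariant modules over quantizations by highest weights viewed as affine functions of $p$, and our order on highest weights is of the same kind. The idea that such modules are governed by weights at torus fixed points belongs to the program of Bezrukavnikov and Okounkov.

\section{Preliminaries on Hamiltonian reductions}
\subsection{Setting}\label{SS_setting}
Fix a split torus $T$ over $\Q$, a cocharacter $\sigma$ and a character $\theta$ of $T$. We write $\XX(T)$ and $\XX_*(T)$ for the character and cocharacter lattices. A subscript $\chi$ on a module denotes a weight space, and $\langle\chi\rangle$ denotes the twist by the one-dimensional module of weight $\chi$.

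A {\it datum} is a triple $(G,K,V)$, where
\begin{itemize}
\item $G$ is a connected reductive group with maximal torus $T$, for which $\sigma$ is central and $\theta$ is regular;
\item $K\subset G$ is a connected subgroup containing $G':=[G,G]$;
\item $V$ is a $G$-module on which $\sigma$ acts by dilations.
\end{itemize}
Let $B=TU$ be the Borel subgroup for which $\theta$ is dominant. Set $T_K:=T\cap K$, and write $\bar\chi$ for the restriction of $\chi\in\XX(T)$ to $T_K$.

Consider the tori $T_K$ and $T_{L'}$, where $L\supset T$ runs over the Levi subgroups of $G$. Call a torus {\it special} if it is nontrivial and is the identity component of the stabilizer of a point of $T^*V$ in one of these. There are finitely many special tori. We always assume that $\theta$ is nontrivial on each of them. This assumption is inherited by $(G,G',V)$, and by $(G^\nu,K^\nu,V^\nu)$ for any $\nu\in\XX_*(T)_\Q$. Here the superscript means fixed points.

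Let $\mu_U:T^*V\to\uf^*$ be the moment map. Let $Z\subset\mu_U^{-1}(0)$ be the open subset where some $U$-invariant function on $T^*V$ of $T_K$-weight $j\bar\theta$, $j>0$, is nonzero. Set
$$X:=Z/U,\qquad Y:=T^*V/\!/K.$$
The torus $T$ acts on $X$ and $Y$. So does the one-dimensional torus $\TT$ dilating $T^*V$, which contracts $Y$ to its vertex. The word ``degree'' refers to the action of $\TT$.

\begin{Lem}\label{Lem:geometry}
The following claims hold.
\begin{enumerate}
\item The map $\mu_U$ is smooth along $Z$, and $Z\to X$ is a $U$-torsor over a smooth quasi-affine symplectic variety. The stabilizers of $T_K$ on $X$ are finite. The quotient $X/T_K$ is projective over $Y$, and a multiple of $\theta$ gives an ample line bundle on it.
\item There is a nonzero $f\in\Q[\tf_K^*]$ such that the locus $X_f$, where $f$ is nonzero on the value of the moment map, is affine and dense.
\item $H^i(X,\Str)^{T_K}=0$ for $i>0$.
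\end{enumerate}
\end{Lem}
\begin{proof}
Put $B_K:=B\cap K$. The scheme $\tilde Z:=K\times_{B_K}\mu_U^{-1}(0)$ is projective over $T^*V$. Its semistable locus for the ample bundle given by $\theta$ is $K\times_{B_K}Z$. The stabilizer of a point with closed orbit in this locus is reductive and conjugate into $B_K$. So its identity component, if nontrivial, is conjugate to a special torus on which $\theta$ is trivial. This is excluded. Hence all semistable points are stable, and $U$ acts freely on $Z$. If $\varphi$ is a function as in the definition of $Z$, then $K\times_UZ_\varphi$ is affine with a free $K$-action, and the quotient is the affine variety $X_\varphi$. This gives (1).

Let $f$ be the product of all coroots and of one nonzero cocharacter of each special subtorus of $T_K$. The group $U$ acts simply transitively on the elements of $\uf^\perp\subset\mathfrak{k}^*$ with a given regular restriction to $\tf_K$. So $\mu_U^{-1}(0)_f=U\times Z^0$ for an affine $T_K$-scheme $Z^0$. The moment map at a point of $T^*V$ vanishes on the Lie algebra of its stabilizer, so the stabilizers of $T_K$ on $Z^0$ are finite. Thus $\tilde Z_f$ is affine with finite stabilizers, and consists of semistable points. We get $X_f=Z^0$. This subset is dense because $X\to\tf_K^*$ is smooth. This proves (2).

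By (2), the projective morphism $X/T_K\to Y$ is generically finite on each component. Its source has finite quotient singularities. Its canonical sheaf is trivial, because $T$ preserves the volume form on $X$. So (3) follows from the Grauert--Riemenschneider theorem.
\end{proof}

We write $h$ for a common multiple of the orders of the stabilizers of $T_K$ on $X$.

\subsection{Fixed points}\label{SS_fixed}
\begin{Lem}\label{Lem:fixed}
For $\nu\in\XX_*(T)_\Q$ we have $X^\nu=Z^\nu/U^\nu$, and this is the variety attached to $(G^\nu,K^\nu,V^\nu)$.
\end{Lem}
\begin{proof}
A torus acting compatibly on a torsor under a unipotent group has a fixed point, and the fixed points form a torsor under the fixed subgroup. This gives the first claim. Next, $\mu_U^{-1}(0)^\nu=\mu_{U^\nu}^{-1}(0)\subset T^*V^\nu$, so it remains to compare the stability conditions. A $K$-semistable point is $K^\nu$-semistable. If a $\nu$-fixed point of $\tilde Z$ is $K$-unstable, then its optimal destabilizing cocharacters form a $\nu$-stable torsor under a unipotent group \cite{Ke}. One of them commutes with $\nu$, so the point is $K^\nu$-unstable.
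\end{proof}

Let $S\subset X^\nu$ be a $T$-stable open subset. Let $S^+$ be the set of $x\in X$ such that $\lim_{t\to0}\nu(t)x$ exists and lies in $S$. It is smooth and locally closed. Let $\mathcal{N}$ be the negative weight part of $TX|_{X^\nu}$. For a $T$-equivariant perfect complex $E$, set
$$\Phi_\nu(E):=E|_{X^\nu}\otimes\det\mathcal{N}[-\rk\mathcal{N}],$$
where the restriction is derived.

\begin{Lem}\label{Lem:Teleman}
If all $\nu$-weights of $\Phi_\nu(E)$ are $\leqslant0$, then
$$R\Gamma_{S^+}(E)^T\cong R\Gamma(S,\Phi_\nu(E))^T.$$
If they are all negative, then both sides vanish.
\end{Lem}
\begin{proof}
As in \cite{Te}, filter by the order of pole along $S^+$ and then by the order of vanishing along $S\subset S^+$. The graded pieces are the cohomology of $\Phi_\nu(E)$ tensored with divided powers of $\mathcal{N}$ and symmetric powers of the conormal bundle of $S$ in $S^+$. Both bundles have negative weights. So only the first piece contributes to weight $0$.
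\end{proof}

We apply this lemma to two finite collections of attracting sets. Each can be ordered so that every member is closed in the complement of the previous ones.
\begin{itemize}
\item[(S1)] Let $X'$ be the variety of $(G,G',V)$. Then $X\subset X'$ is the preimage of the semistable locus for the action of $T_K/T_{G'}$ on $X'/T_{G'}$. The Kempf--Ness stratification writes $X'\setminus X$ as a disjoint union of sets $S^+$, where $S$ is open in $(X')^\nu$ and $0\neq\nu\in\XX_*(T_K)$.
\item[(S2)] Let $K=G'$. Take the nonempty sets $(X^\nu)^+$ with $\nu\in\sigma+\XX_*(T_K)_\Q$. They are unions of preimages of the Bia\l ynicki-Birula cells for $\sigma$ on $X/T_K$. They are disjoint and cover the fiber over the vertex of $Y$.
\end{itemize}

\subsection{The tree of data and its forms}
Starting with a fixed datum, the {\it root}, we alternate two operations:
\begin{itemize}
\item[(a)] pass from $(G,K,V)$ to $(G,G',V)$;
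\item[(b)] if $K=G'\neq\{1\}$, pass to all $(G^\nu,K^\nu,V^\nu)$ with $\nu$ as in (S2).
\end{itemize}
In (b) we have $\nu\neq\sigma$, since $V^\sigma=0$ and $0\notin Z$. So the semisimple rank drops. We get a finite tree of data, all with the same $T,\sigma,\theta$.

Let $z=(z_1,\ldots,z_l)$ be homogeneous generators of positive degree of $\Q[T^*V]^G$ for the root. The morphisms $T^*V^\nu/\!/G^\nu\to T^*V/\!/G$ are finite \cite{Lu2}. So $\Q[Y]^T$ is finite over the polynomial ring $\Q[z]$ at every vertex of the tree.

We choose flat forms of all these objects over a finite localization $\Ring$ of $\Z$. We localize $\Ring$ so that the claims above hold over $\Ring$ and over its residue fields. For an $\Ring$-algebra $\mathsf{B}$, set
$$\hat X_{\mathsf B}:=X\times_{\Spec\Ring[z]}\Spec\mathsf{B}[[z]].$$
We omit the subscript when the base is clear. Lemma \ref{Lem:Teleman} holds on $\hat X_\F$ with the same proof.

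\subsection{Tilting families}\label{SS_tilting}
Consider a set of $T$-equivariant vector bundles on $\hat X$ that is a finite union of orbits under the twists by $\XX(T/T_K)$. We call it a {\it tilting family} if $\Ext^{>0}_T$ vanishes between its members and they generate $D^b\Coh^T(\hat X)$ as a thick subcategory.

We use the standard consequences over $\F$, compare \cite[Section 2]{BK}. The endomorphism algebra $\Lambda$ of the family is $\XX(T/T_K)$-graded and finite over the graded local ring $\F[Y]\otimes_{\F[z]}\F[[z]]$. It has finite global dimension because $\hat X$ is regular, and $D^b\Coh^T(\hat X)$ is the bounded derived category of finitely generated graded $\Lambda$-modules. Let $\D_0$ be the subcategory of complexes supported over the vertex of $Y$. It corresponds to the complexes with finite dimensional cohomology. So the family defines a bounded t-structure on $\D_0$ whose heart has finite length.

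Call two tilting families {\it equivalent} if they have the same indecomposable summands. This holds if $\Ext_T^{>0}$ vanishes between them in both directions. It also holds if they define the same t-structure on $\D_0$. Both claims follow by looking at minimal complexes of projective $\Lambda$-modules.

\section{Quantizations in characteristic $p$}
In this section we fix a vertex of the tree and work over $\F_p$ with $p\gg0$. We write $\Fr:X\to X^{(1)}$ for the Frobenius morphism and $T_1,U_1$ for Frobenius kernels.

\subsection{Quantum Hamiltonian reduction}
Let $x_i$ be coordinates on $V$ and let $\xi_i$ be the dual coordinates. Let $D_\hbar$ be the graded Weyl algebra with $[\partial_i,x_j]=\delta_{ij}\hbar^2$, where $x_i,\partial_i,\hbar$ have degree $1$. It is a vector bundle on $(T^*V)^{(1)}\times\mathbb{A}^1$. The action on functions gives a map $\mathfrak{g}\to D_\hbar$. The sheaf $D_\hbar/D_\hbar\uf$ lives on $\mu_U^{-1}(0)^{(1)}\times\mathbb{A}^1$, and we restrict it to $Z^{(1)}\times\mathbb{A}^1$. As in \cite{BFG}, its $U$-invariants form a sheaf of algebras $\A_\hbar$ on $X^{(1)}\times\mathbb{A}^1$. Let $\A$ be the fiber of $\A_\hbar$ at $\hbar=1$.

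We will often use the following consequence of the projectivity of $X/T_K\to Y$.
\begin{itemize}
\item[($*$)] Every nonempty closed $T_K\times\TT$-stable subset of $X^{(1)}\times\mathbb{A}^1$ meets $\hbar=0$.
\end{itemize}

\begin{Lem}\label{Lem:reduction}
The sheaf $D_\hbar/D_\hbar\uf$ is a vector bundle of rank $p^{\dim Z}$ on $Z^{(1)}\times\mathbb{A}^1$. The sheaf $\A_\hbar$ is a vector bundle, its formation commutes with base change in $\hbar$, and its fiber at $\hbar=0$ is $\Fr_*\Str_X$.
\end{Lem}
\begin{proof}
The components of $\mu_U$ form a regular sequence along $Z$. So $D_\hbar/D_\hbar\uf$ has no $\hbar$-torsion, and its fiber at $\hbar=0$ is $\Fr_*\Str_Z$. This fiber is locally free of rank $p^{\dim Z}$. Its fibers at points are free $U_1$-modules, because $U$ acts freely on $Z$. These properties are open, so they hold everywhere by ($*$). Hence the $U_1$-invariants form a subbundle compatible with base change, and it descends along $Z^{(1)}\to X^{(1)}$.
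\end{proof}

\subsection{Splitting bundles}\label{SS_splitting}
Let $y_i$ be a second copy of the coordinates $x_i$. On $T^*V$ consider the bundle with connection
$$\Fo_V:=\Str[y]/(y_i^p),\qquad \nabla:=d-\sum_i(\partial_{y_i}+\xi_i)\,dx_i+\sum_i y_i\,d\xi_i.$$
The Weyl algebra at $\hbar=1$ acts on $\Fo_V$ by the $\Str$-linear operators $\rho(x_i)=x_i+y_i$ and $\rho(\partial_i)=\partial_{y_i}+\xi_i$. All these structures are $\operatorname{GL}(V)$-equivariant. Direct computation shows the following.
\begin{itemize}
\item The connection is flat. Its $p$-curvature is the scalar $-\Fr^*\eta$, where $\eta=\sum\xi_i\,dx_i$.
\item The action $\rho$ commutes with $\nabla$, and identifies the Frobenius pullback of the Weyl algebra with $\mathcal{E}nd(\Fo_V)$.
\item The equivariant structure makes $a\in\mathfrak{g}$ act by $\nabla_a+\rho(a)$.
\end{itemize}

Over $Z$ the restricted enveloping algebra $u(\uf)$ acts on $\Fo_V$ through $\rho$. If $W$ is a fiber of $\Fo_V$, then the corresponding fiber of $D_\hbar/D_\hbar\uf$ at $\hbar=1$ is $\Hom(W^\uf,W)$. So $\dim W^\uf=p^{\dim V-\dim U}$ by Lemma \ref{Lem:reduction}. Since $u(\uf)$ is a local Frobenius algebra, $W$ is a free $u(\uf)$-module.

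Thus the $\rho(\uf)$-invariants form a subbundle of $\Fo_V|_Z$. By the last property above, this subbundle descends to $X$ together with its connection. Denote the result by $\Fo$. Then $\mathcal{E}nd(\Fo)=\Fr^*\A$, compatibly with connections. The form $\eta$ descends to $X$ as well.

We now cancel the $p$-curvature. Let $\mathbf{C}$ be the Cartier operator, and identify $X^{(1)}$ with $X$. By Lemma \ref{Lem:geometry}(3), the sheaf $\Fr_*\Str/\Str$ of locally exact $1$-forms has no $T$-invariant $H^1$. So we can choose closed $T$-invariant $1$-forms $\alpha_j$ of degree $2p^j$, $j\geqslant1$, with $\mathbf{C}\alpha_1=\eta$ and $\mathbf{C}\alpha_{j+1}=\alpha_j$. The invariant $1$-forms are a finite graded $\F_p[z]$-module, so $\alpha:=-\sum_j\alpha_j$ converges on $\hat X$. We have $\alpha-\mathbf{C}\alpha=\eta$, which means that $\nabla+\alpha$ has zero $p$-curvature. By Cartier descent \cite{Kz}, the horizontal sections form a $T$-equivariant bundle $\V$ on $\hat X^{(1)}$, and
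$$\Fr^*\V=\Fo,\qquad \mathcal{E}nd(\V)=\A.$$

\begin{Lem}\label{Lem:choice}
Up to equivariant isomorphism, $\V$ does not depend on the forms $\alpha_j$.
\end{Lem}
\begin{proof}
Take the first $j$ where two choices differ. Their difference is killed by $\mathbf{C}$, so it equals $d\varphi$ for an invariant function $\varphi$ of degree $2p^j$. The Artin--Hasse exponential of $\varphi$ is an invariant unit on $\hat X$ with logarithmic derivative $\sum_{i\geqslant0}\varphi^{p^i-1}d\varphi$. Subtracting this series gives another admissible choice, which agrees with the first one up to index $j$. The product of the units obtained by repeating this converges and gives the isomorphism.
\end{proof}

For $\chi\in\XX(T)$ set
$$\V[\chi]:=(\V\langle-\chi\rangle)^{T_1}.$$
Identifying $(\hat X^{(1)},T/T_1)$ with $(\hat X,T)$, we view $\V[\chi]$ as a $T$-equivariant bundle on $\hat X$. Then $\V[\chi+p\gamma]=\V[\chi]\langle-\gamma\rangle$.

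\subsection{Restrictions}
Let $w$ run over the weights of the coordinates $x_i$, with multiplicities, and let $\beta$ run over the roots of $U$. For $\nu\in\XX_*(T)_\Q$ put
$$\delta_\nu:=\sum_{\langle\nu,w\rangle<0}w+\sum_{\langle\nu,\beta\rangle>0}\beta,\qquad
a_\nu:=\langle\nu,\delta_\nu\rangle,\qquad b_\nu:=\langle\nu,\delta_{-\nu}\rangle.$$
The $\nu$-weight of the line bundle $\det\mathcal{N}$ from Section \ref{SS_fixed} is $a_\nu-b_\nu$.

\begin{Prop}\label{Prop:restriction}
The following claims hold.
\begin{enumerate}
\item In operation (a), the bundle $\V[\chi]$ on $\hat X'$ restricts to $\V[\chi]$ on $\hat X$.
\item The $\nu$-weights of $\V[\chi]|_{\hat X^\nu}$ lie in the interval
$$\Big[a_\nu-\frac{\langle\nu,\chi\rangle+a_\nu}{p},\ b_\nu-\frac{\langle\nu,\chi\rangle+b_\nu}{p}\Big].$$
\item In operation (b), write $\V^\nu$ for the bundle attached to $(G^\nu,K^\nu,V^\nu)$. The component of $\V[\chi]|_{\hat X^\nu}$ whose weight is the left end of this interval is $\V^\nu[\chi+\delta_\nu]\langle\delta_\nu\rangle$.
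\item Let $M:=(V\cap Z)/U$ be the zero section. Then $M\subset\hat X$ and $\V|_{M^{(1)}}=\Fr_*\Str_M$.
\end{enumerate}
\end{Prop}
\begin{proof}
The forms $\alpha_j$ restrict to admissible forms on open subsets and on fixed loci. So (1) follows from Lemma \ref{Lem:choice}.

The lowest weight part of $\Fo_V|_{Z^\nu}$ is $\Fo_{V^\nu}\cdot\prod_{\langle\nu,w\rangle<0}y_w^{p-1}$, and $\uf^\nu$ acts on it through the first factor. Let $\iota$ be the product of the $(p-1)$st powers of the root vectors with $\langle\nu,\beta\rangle>0$. It spans the socle of the restricted enveloping algebra of the positive part of $\uf$, so it is $U^\nu$-invariant. In a graded free $u(\uf)$-module, $\iota$ maps the $\uf^\nu$-invariants of the lowest weight part isomorphically onto the lowest weight part of the $\uf$-invariants. Indeed, for $u(\uf)$ itself this is clear from the PBW basis. The operator $\rho(\iota)$ is horizontal. So the lowest weight part of $\Fo|_{X^\nu}$, with its connection, is the bundle $\Fo$ of $(G^\nu,K^\nu,V^\nu)$ twisted by $(p-1)\delta_\nu$. Now apply Cartier descent and take $T_1$-components. This gives (3) and the lower bound in (2). Replacing $\nu$ by $-\nu$ gives the upper bound.

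On $M$ the actions of $\TT$ and $\sigma$ agree. So the $z_i$ and the $\alpha_j$ vanish on $M$. The horizontal sections of $\Fo_V|_{\xi=0}$ are the functions of $x+y$, and they form $\Fr_*\Str_V$. Taking $U$-invariants gives (4).
\end{proof}

\subsection{Ext vanishing}
\begin{Lem}\label{Lem:vanishing}
For each $\gamma\in\XX(T_K)$ there is a nonzero $g_\gamma\in\Ring[\tf_K^*]$ with the following property for $p\gg0$. If $\bar\chi'-\bar\chi=\gamma$ and $g_\gamma(\bar\chi')\neq0$ in $\F_p$, then $\Ext^{>0}_T(\V[\chi],\V[\chi'])=0$.
\end{Lem}
\begin{proof}
The algebras $D_\hbar/\hbar^j$ localize on $T^*V$ over $\Ring$. So Hamiltonian reduction gives flat deformations of $\Str_{X_\Ring}$ over $\Ring[\hbar]/(\hbar^j)$, whose reductions modulo $p$ are $\A_\hbar/\hbar^j$. Take their $i$th cohomology in $T_K$-weight $\gamma$. The degrees in $H^*(X,\Str)_\gamma$ are bounded below, so this cohomology stabilizes in each degree as $j$ grows. Sum the stable values over all degrees and put $\hbar=1$. Denote the result by $H^i_\gamma$.

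By Lemma \ref{Lem:geometry}(3), $H^0_0$ is a filtered algebra with associated graded $\Ring[X]^{T_K}$. It contains $\tf_K$ in its center. Each $H^i_\gamma$ is a finitely generated left $H^0_0$-module, by the graded Nakayama lemma. Multiplication by $p$ gives exact sequences
\begin{equation}\label{eq:Bockstein}
0\to H^i_\gamma/p\to H^i(X^{(1)},\A)_\gamma\to H^{i+1}_\gamma.
\end{equation}

By generic freeness there is a nonzero $g\in\Ring[\tf_K^*]$ such that every $H^i_\gamma[g^{-1}]$ is free over $\Ring[\tf_K^*][g^{-1}]$. Let $i>0$. By Lemma \ref{Lem:geometry}(2), the middle term of (\ref{eq:Bockstein}) is killed by a power of $f$ evaluated on the $p$-center. This is the nonzero polynomial obtained from $f$ by the substitution $a\mapsto a^p-a^{[p]}$, $a\in\tf_K$. So $H^i_\gamma/p$ is torsion over $\F_p[\tf_K^*]$, and the free module $H^i_\gamma[g^{-1}]$ is zero. Using (\ref{eq:Bockstein}) again, we see that a fixed power $g_\gamma$ of $g$ kills $H^{>0}(X^{(1)},\A)_\gamma$ for all $p\gg0$.

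The group $\Ext_T^i(\V[\chi],\V[\chi'])$ is a direct summand of $H^i(\hat X^{(1)},\A)_\gamma$. An element $a\in\tf_K$ acts on it as $\rho(a)$ acts on $\V[\chi']$, that is, by $\chi'(a)+\alpha(a)$. The function $\alpha(a)$ is topologically nilpotent. So $g_\gamma$ acts invertibly, and the group is zero.
\end{proof}

\subsection{Generation}
The next lemma quantizes an argument of Orlov \cite{Or}.

\begin{Lem}\label{Lem:generation}
There is a finite set $\Omega_0\subset\XX(T_K)$ with the following property for $p\gg0$. For every $\lambda\in\XX(T_K)$, the bundles $\V[\chi]$ with $\bar\chi\in\lambda+\Omega_0$ generate $D^b\Coh^T(\hat X)$. So do the bundles $\Str\langle\chi\rangle$ with $\bar\chi\in\lambda+\Omega_0$.
\end{Lem}
\begin{proof}
Choose a finite set $\Xi=-\Xi\subset\XX(T_K)$ that maps onto the character group of every stabilizer, and put $\Xi_j:=\Xi+jh\bar\theta$. For $j\gg0$, a given equivariant coherent sheaf on $X$ is generated by sections of weights in $\Xi_j$ and has no higher cohomology in these weights. So for $\bar\chi\in\Xi_0$ there is a $T\times\TT$-equivariant exact sequence over $\Ring$
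\begin{equation}\label{eq:resolution}
P_{\dim X}\to\cdots\to P_0\to\Str\langle\chi\rangle\to0.
\end{equation}
Here $P_i$ is a sum of bundles $\Str\langle\chi'\rangle$ with $\bar\chi'\in\Xi_{j_i}$, we have $1\leqslant j_i\leqslant c$ for a constant $c$, and the image of $P_i$ has no $H^1$ in the weights $\Xi_{j_i}$.

Replace $\Str$ by $\A_\hbar$. The sequence lifts, one term at a time, to an exact sequence of right $\A_\hbar$-modules. Indeed, the generating sections lift by the vanishing of $H^1$, the lifted map is onto by ($*$), and its kernel is flat over $\hbar$. Twist by any character, put $\hbar=1$, and apply the exact functor $(\bullet\otimes_\A\V)^{T_1}$. This functor sends $\A\langle\chi\rangle$ to $\V[-\chi]$. Since $\Ext^{>\dim X}_T$ vanishes between vector bundles, the last term of the resulting sequence is a direct summand of the complex formed by the others.

So the $\V[\chi]$ with $\bar\chi\in\lambda+\Xi_0$ are generated by those with $\bar\chi\in\lambda+\Xi_j$, $-c\leqslant j\leqslant-1$. Using left modules and dualizing, we get the same for $1\leqslant j\leqslant c$. Set $\Omega_0:=\Xi_1\cup\ldots\cup\Xi_c$. Since $\lambda$ was arbitrary, our family generates all $\V[\chi]$ with $\bar\chi\in\bigcup_{j\in\Z}(\lambda+\Xi_j)$.

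Now repeat the construction of (\ref{eq:resolution}) for an arbitrary $\chi$, this time with no bound on $c$. It shows that every $\V[\chi]$ is generated. The set of all $\V[\chi]$ is stable under all twists, has no common zero, and $\hat X$ is quasi-affine. So every equivariant coherent sheaf has a resolution by sums of these bundles, and truncating it finishes the proof. The argument for $\Str\langle\chi\rangle$ is the same.
\end{proof}

\section{Independence of $p$}
\subsection{Choice of parameters}\label{SS_parameters}
We attach a finite set $\Omega\subset\XX(T_K)$ to each vertex of the tree. At the root it has the form $\lambda+\Omega_1$. Under operation (a) we restrict $\Omega$ to $T_{G'}$. Under operation (b) we replace it by $\Omega+\bar\delta_\nu$. For $\nu$ as in (S2), consider the affine function
$$c_\nu(\bar\chi):=\langle\nu-\sigma,\bar\chi\rangle+a_\nu.$$
We require the following at each vertex.
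\begin{itemize}
\item[(i)] $\Omega$ contains a translate of the set $\Omega_0$ from Lemma \ref{Lem:generation}.
\item[(ii)] $g_{\bar\chi'-\bar\chi}(\bar\chi')\neq0$ for all $\bar\chi,\bar\chi'\in\Omega$.
\item[(iii)] For $\nu$ as in (S1), the numbers $\langle\nu,\bar\chi\rangle$, $\bar\chi\in\Omega$, have a common sign and exceed $|a_\nu|$ and $|b_\nu|$ in absolute value.
\item[(iv)] For distinct $\nu,\nu'$ as in (S2), either $c_\nu<c_{\nu'}$ on all of $\Omega$ or $c_\nu>c_{\nu'}$ on all of $\Omega$.
\end{itemize}
Condition (i) holds once $\Omega_1$ is large. For fixed $\Omega_1$, the other conditions hold for all lattice points $\lambda$ outside a hypersurface. We fix such $\Omega_1$ and $\lambda$. They do not depend on $p$.

By Lemmas \ref{Lem:vanishing} and \ref{Lem:generation}, for $p\gg0$ the family
$$\V_\Omega:=\{\V[\chi]\mid\bar\chi\in\Omega\}$$
is tilting at every vertex.

\subsection{Forms in characteristic $0$}\label{SS_forms}
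Fix one large prime $q$. It is to be large enough for the above and for the estimates in Steps 2 and 3 of Section \ref{SS_proof}, which depend only on the sets $\Omega$.

\begin{Lem}\label{Lem:forms}
There are a ring $\Num$ as in Theorem \ref{Thm:decomp} and, at each vertex, equivariant bundles $\W[\chi]$, $\bar\chi\in\Omega$, on $\hat X_\Num$ with the following property. For every $\Num\to\F$, their reductions form tilting families $\W_\Omega$. They satisfy (1)--(3) of Proposition \ref{Prop:restriction} with $q$ in place of $p$, for all $\nu$ occurring in (S1) and (S2).
\end{Lem}
\begin{proof}
Start with the bundles $\V[\chi]$ in characteristic $q$. Up to twist there are finitely many. Since $\Ext^2_T$ vanishes, they lift modulo all powers of $q$. The lifts algebraize to $\hat X_{\Z_q}$: weight spaces of cohomology are finite over $\Z_q[[z]]$, so the usual proof of Grothendieck's existence theorem applies. By the Nakayama lemma, the Ext vanishing, the generation property and the vanishing of weight components on $\hat X^\nu$ persist. The isomorphisms in (1) and (3) lift because $\Ext^1_T$ vanishes.

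By Popescu's theorem \cite{Po}, $\Z_q[[z]]$ is a filtered colimit of smooth $\Ring[z]$-algebras $\mathsf{C}$. The bundles and the isomorphisms descend to $X\times_{\Spec\Ring[z]}\Spec\mathsf{C}$ for some $\mathsf{C}$. Enlarging $\mathsf{C}$, we keep the vanishing of weight components. We also keep the Ext vanishing, since the Ext modules are finitely generated. Finally, we keep the finitely many diagrams that express the line bundles of Lemma \ref{Lem:generation} through our family.

The $\Ring$-algebra $\mathsf{C}/(z)$ is smooth and nonzero, so it maps to a suitable $\Num$. By smoothness this map lifts to $\mathsf{C}\to\Num[[z]]$. Define $\W[\chi]$ by base change. The rings $\mathsf{C}$, $\Num[[z]]$ and $\F[[z]]$ are all Tor-independent from $X$ over $\Ring[z]$. So the listed properties pass to $\hat X_\Num$ and $\hat X_\F$.
\end{proof}

\subsection{Main result}
\begin{Thm}\label{Thm:independence}
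For $p\gg0$ and every $\Num\to\F=\overline{\F}_p$, the tilting families $\V_\Omega$ and $\W_\Omega$ on $\hat X_\F$ are equivalent at every vertex of the tree.
\end{Thm}

\subsection{Proof of Theorem \ref{Thm:independence}}\label{SS_proof}
We use induction from the leaves to the root.

{\it Step 1}. Suppose $K=\{1\}$. Then $X=T^*V$, and every equivariant bundle on $\hat X$ is a sum of bundles $\Str\langle\chi\rangle$. Both families are stable under all twists, so they are equivalent.

{\it Step 2}. Suppose the claim is known for $(G,G',V)$. We deduce it for $(G,K,V)$. Take $\nu$ as in (S1), and let $\bar\chi\in\Omega$. The $\nu$-weights of $\V[\chi]$ and $\W[\chi]$ on $(\hat X')^\nu$ are integers. By Proposition \ref{Prop:restriction}(2) and condition (iii), for large $p$ and $q$ they lie in $[a_\nu,b_\nu-1]$ if $\nu$ is positive on $\Omega$, and in $[a_\nu+1,b_\nu]$ otherwise.

Let $E$ be the Hom sheaf between two of these bundles. Its weights are less than $b_\nu-a_\nu$, so $\Phi_\nu(E)$ has negative weights. By Lemma \ref{Lem:Teleman}, $R\Gamma(\hat X,E)^T=R\Gamma(\hat X',E)^T$. The right hand side has no higher cohomology, by the inductive assumption. So the two families on $\hat X$ are equivalent.

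{\it Step 3}. From now on $K=G'\neq\{1\}$, and the claim is known on every $X^\nu$ from (S2). In this step we define highest weights without reference to either family.

A {\it level} is a pair $\ell=(\kappa,\nu)$, where $\nu$ is as in (S2) and $\kappa\in\langle\nu,\XX(T)\rangle$. We order the levels first by $\kappa$ and then by $c_\nu$. By (iv), this is a total order. For $E\in\D_0$, let $\Phi_\ell(E)$ be the component of $\nu$-weight $\kappa$ in $\Phi_\nu(E)\langle-\delta_\nu\rangle$. If $E\neq0$, then its support has projective image in $X/T_K$ and so meets some $X^\nu$. Hence there is a largest level with $\Phi_\ell(E)\neq0$. Denote it by $\lev(E)$, and put $\lev(0):=-\infty$.

Fix $\ell=(\kappa,\nu)$. Let $\V_\ell\subset\V_\Omega$ consist of the $\V[\chi]$ with $\langle\nu,\chi+\delta_\nu\rangle=-p\kappa$. We claim that, for such $\chi$ and for $\lev(E)\leqslant\ell$,
\begin{equation}\label{eq:top}
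R\Hom_T(\V[\chi],E)\cong R\Hom_T(\V^\nu[\chi+\delta_\nu],\Phi_\ell(E)).
\end{equation}
By Proposition \ref{Prop:restriction}(2), every $\nu'$-weight $\kappa'$ of $\V[\chi]\langle-\delta_{\nu'}\rangle$ on $\hat X^{\nu'}$ satisfies
$$\kappa'\geqslant-\frac{\langle\nu',\chi+\delta_{\nu'}\rangle}{p}=\kappa+\frac{c_\nu(\bar\chi)-c_{\nu'}(\bar\chi)}{p}.$$
The numbers $\kappa,\kappa'$ have bounded denominators, and the last numerator is bounded. So for large $p$ we get $(\kappa',\nu')\geqslant\ell$. It follows that $\Phi_{\nu'}(\V[\chi]^*\otimes E)$ has negative weights for $\nu'\neq\nu$, and nonpositive weights for $\nu'=\nu$. Now Lemma \ref{Lem:Teleman}, applied to (S2), and Proposition \ref{Prop:restriction}(3) give (\ref{eq:top}).

The same argument proves (\ref{eq:top}) for $\W$, with $q$ in place of $p$ in the definition of $\W_\ell$. The levels, their order and the functors $\Phi_\ell$ are the same in both cases.

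{\it Step 4}. Let $H^j_\V$ and $H^j_\W$ be the cohomology functors of the two t-structures on $\D_0$. We claim that, for $0\neq E\in\D_0$, the following hold.
\begin{itemize}
\item[(L1)] Every subquotient of $H^j_\V(E)$ or of $H^j_\W(E)$ has level at most $\lev(E)$.
\item[(L2)] We have $\lev H^j_\V(E)=\lev(E)$ if and only if $\lev H^j_\W(E)=\lev(E)$.
\end{itemize}
Each member of the tilting family on $\hat X^\nu$ has a single $\nu$-weight. The members of weight $\kappa$ are exactly the bundles on the right of (\ref{eq:top}), so they detect whether $\Phi_\ell(E)$ is zero. Therefore $\lev(E)$ is the largest $\ell$ with $R\Hom_T(\V_\ell,E)\neq0$. The functors $R\Hom_T(\V_\ell,\bullet)$ are t-exact, which gives (L1) for $\V$. The same applies to $\W$.

Now put $\ell=\lev(E)$. By (\ref{eq:top}), $H^j_\V(E)$ has level $\ell$ if and only if some member of the family on $\hat X^\nu$ has a nonzero $\Ext^j_T$ to $\Phi_\ell(E)$. The two families on $\hat X^\nu$ are equivalent, so (L2) follows.

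{\it Step 5}. We show that the two t-structures coincide. Let $j$ be the largest integer such that $H^j_\W(L)\neq0$ for some simple object $L$ in the heart of $\V$. It exists because $\W_\Omega$ consists, up to twist, of finitely many perfect complexes. Suppose $j>0$.

Choose a simple quotient $L'$ of $H^j_\W(L)$ in the heart of $\W$. It gives a nonzero morphism $L\to L'[-j]$. Since $H^j_\V(L)=0$, (L1) and (L2) imply
$$\lev(L')<\lev(L).$$
On the other hand, by the maximality of $j$, no object in the heart of $\V$ has a nonzero morphism to $L'[-i]$ with $i>j$. So $H^{-i}_\V(L')=0$ for $i>j$, and our morphism embeds $L$ into $H^{-j}_\V(L')$. By (L1), $\lev(L)\leqslant\lev(L')$. This is a contradiction.

So the subcategory $\D_0^{\leqslant0}$ for $\V$ is contained in the one for $\W$. By symmetry they are equal. As recalled in Section \ref{SS_tilting}, the two families are therefore equivalent. \qed

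\section{Applications}
\subsection{Multiplicities}\label{SS_mult}
We now work at the root and assume that $G=K\times\Gm$, where the second factor is $\sigma$. Put $r:=\dim T_K$. For $\chi\in\XX(T_K)$ set
$$\V_\chi:=\bigoplus_{j=0}^{p-1}\V[(\chi,j)].$$
Let $\KK$ be the quotient of the ring $K_0^T(\hat X_\F)\otimes\Q$ in which the twists by $\XX(\Gm)$ are trivial. Write $e^\gamma\in\KK$ for the class of $\Str\langle\gamma\rangle$ and $v_\chi\in\KK$ for the class of $\V_\chi$.

Let $\Lambda$ be the endomorphism algebra of $\W_\Omega$ over $\Num$. Its fiber at the vertex of $Y$ is a finite graded $\Num$-algebra. Enlarge $\Num$ so that this fiber is a nilpotent extension of a product of matrix algebras. Lifting idempotents, we get bundles $\Pro_1,\ldots,\Pro_n$ on $\hat X_\Num$. Their reductions represent the indecomposable summands of $\W_\Omega$ up to twist, and so form a basis of $\KK$. The coordinates in this basis are Euler pairings with the corresponding simple objects $L_i\in\D_0$, which are defined over $\Num$. In particular, the coordinates of $1$ and the matrices of multiplication by $e^\gamma$ are independent of $p$.

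Let $E$ be a $T_K$-equivariant coherent sheaf on $X$ supported over the vertex. The Euler characteristic of $R\Gamma(E)_\chi$, as a function of $\chi$, is a polynomial of degree at most $\dim X$ on each coset of $h\XX(T_K)$. Call such functions {\it quasi-polynomials}. Pairing with the $L_i$, we deduce that
\begin{equation}\label{eq:unipotent}
(e^{h\gamma}-1)^{\dim X+1}=0.
\end{equation}
So for $p\nmid h$ there is a unique $\epsilon^\gamma\in\Q[e^\gamma]$ such that $(\epsilon^\gamma)^p=e^\gamma$ and $(\epsilon^\gamma)^h$ is unipotent. Put $[x]_p:=1+x+\cdots+x^{p-1}$. The elements $[e^\gamma]_p$ and $[\epsilon^\gamma]_p$ are invertible in $\KK$.

\begin{Prop}\label{Prop:class}
For $p\gg0$ and all $\chi\in\XX(T_K)$ we have
$$v_\chi=p^{-r}\,\epsilon^{-\chi}\prod_w[\epsilon^w]_p\prod_\beta[\epsilon^{-\beta}]_p^{-1}.$$
\end{Prop}
\begin{proof}
The $i$th coordinate of $v_\chi$ is the Euler characteristic of $R\Gamma(\V^*\otimes L_i)_{-\chi}$. The cohomology sheaves of $\V^*\otimes L_i$ are $\A$-modules supported over the vertex. Extend them to $\hbar$-flat, $T_K\times\TT$-equivariant coherent $\A_\hbar$-modules. Euler characteristics are constant in these families, and the fibers at $\hbar=0$ are coherent sheaves on $X$ supported over the vertex. So $\chi\mapsto v_\chi$ is a quasi-polynomial.

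We also have $v_{\chi+p\gamma}=e^{-\gamma}v_\chi$. Consider the $\KK$-valued quasi-polynomials with this property. On them, the shift by $\gamma$ followed by multiplication by $\epsilon^\gamma$ has trivial $p$th power and unipotent $h$th power. So it is the identity, and $v_\chi=\epsilon^{-\chi}v_0$.

Let $\psi$ be the ring endomorphism of $\KK$ induced by $\Fr^*$. We have $\psi(\epsilon^\gamma)=e^\gamma$. From $\Fo=\Fr^*\V$ we get
$$[\Fo]=\sum_{\chi\bmod p}\psi(v_\chi)e^\chi=p^r\psi(v_0).$$
The socle filtration of the fiberwise free $u(\uf)$-module $\Fo_V|_Z$ is $B$-stable. It gives
$$[\Fo]\prod_\beta[e^{-\beta}]_p=\prod_w[e^w]_p.$$
So the required formula holds after applying $\psi$.

It remains to see that $\psi$ is bijective. For an equivariant bundle $E$, the class of $\Fr^*\Fr_*E$ lies in the image of $\psi$, because all $e^\gamma$ do. By the canonical filtration, this class is $[E]$ times the class of the truncated symmetric algebra of $\Omega^1_X$. The latter is a product of factors $[e^{\pm w}]_p$ and $[e^{\pm\beta}]_p^{-1}$, so it is invertible. Thus $\psi$ is a surjective endomorphism of a finite dimensional space.
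\end{proof}

This formula depends on $p$ modulo $h$, and we remove the dependence by averaging. Take a basis $\gamma_1,\ldots,\gamma_r$ of $\XX(T_K)$. Define integers $n_\gamma\geqslant0$ by the identity in the group ring
$$\sum_\gamma n_\gamma t^\gamma=\prod_{i=1}^r\big(1+t^{\gamma_i}+\cdots+t^{(h-1)\gamma_i}\big)^{\dim X+1}.$$
Note that $n_0=1$. In Section \ref{SS_parameters} we choose $\Omega_1$ to contain all $\gamma$ with $n_\gamma\neq0$.

\begin{Prop}\label{Prop:polynomial}
There are $m_i\in\Q[x]$ such that, for $p\gg0$, the bundle $\bigoplus_\gamma\V_{\lambda+\gamma}^{\oplus n_\gamma}$ is $T_K$-equivariantly isomorphic to $\bigoplus_i\Pro_{i,\F}^{\oplus m_i(p)}$.
\end{Prop}
\begin{proof}
By Theorem \ref{Thm:independence}, the bundle is a sum of twists of the $\Pro_{i,\F}$ by $\XX(\Gm)$. The multiplicities are the coordinates of $v_\lambda\sum_\gamma n_\gamma\epsilon^{-\gamma}$. By (\ref{eq:unipotent}), the second factor vanishes on each joint generalized eigenspace of the $e^\gamma$, except the one where all $e^\gamma$ are unipotent. There $\epsilon^\gamma=\exp(p^{-1}\log e^\gamma)$. So there $p^{-1}[\epsilon^\gamma]_p$ is unipotent, and both it and its inverse are polynomials in $p^{-1}$. By Proposition \ref{Prop:class}, the multiplicities are given by fixed elements of $\Q[p,p^{-1}]$. They take integer values at all large primes, so they are polynomials.
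\end{proof}

\subsection{Frobenius pushforwards}
\begin{proof}[Proof of Theorem \ref{Thm:decomp}]
Choose a $G_0$-module $V_1$ that contains the trivial module and such that the highest weights of $V_1^*$ span the rational weight space of $G_0$. Set
$$V:=V_0\oplus V_1,\qquad K:=G_0\times\Gm,\qquad G:=K\times\Gm.$$
The first $\Gm$ dilates $V_1$ and the second dilates $V$. Then $\Q[V]^K=R$. The $T_K$-weights of $\Q[V]^U$ form a Zariski dense monoid of dominant weights. So we can choose in this monoid both $\bar\theta$, subject to Section \ref{SS_setting}, and $\lambda$, subject to Section \ref{SS_parameters}.

The zero section $M$ is then nonempty and irreducible. The morphism $M/T_K\to\Spec R$ is projective and dominant, and $\Gamma(M,\Str)_\lambda\neq0$. Put
$$N:=\bigoplus_\gamma\Gamma(M,\Str)_{\lambda+\gamma}^{\oplus n_\gamma},\qquad N_i:=\Gamma(M,\Pro_i|_M)^{T_K}.$$
These are finitely generated torsion-free $R_\Num$-modules, and $N\neq0$. After a finite localization of $\Num$, their formation commutes with reduction.

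Restrict the isomorphism of Proposition \ref{Prop:polynomial} to $M$ and take $T_K$-invariant sections. By Proposition \ref{Prop:restriction}(4), we get $\Fr_*N_\F\cong\bigoplus_iN_{i,\F}^{\oplus m_i(p)}$. Since $R_\F$ and $N_\F$ are defined over $\F_p$, we have $\Fr_*N_\F\cong F_*N_\F$. Finally, we discard the $N_i$ that are zero and invert the small primes in $\Num$.
\end{proof}

\subsection{Limits}
\begin{proof}[Proof of Theorem \ref{Thm:limit}]
We may assume that $d:=\dim R>0$. The pair $(H^\circ,V_0)$ has a split form over $\Q$. Apply Theorem \ref{Thm:decomp} to it. The ring $\C[V_0]^{H^\circ}$ is finite over $R$, so we may view $N$ and the $N_i$ as finitely generated torsion-free $R$-modules. Comparing ranks gives
\begin{equation}\label{eq:ranks}
\sum_i m_i(p)\rk N_i=p^d\rk N.
\end{equation}
In particular $\deg m_i\leqslant d$. Let $\mu_i\in\Q$ be the coefficient of $x^d$ in $m_i$. Below we enlarge $\mathsf{S}\supset\Num$ finitely many times, and all constants are independent of $\mathsf{S}\to\F$ and of $e$.

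We use a uniform convergence argument of the kind found in \cite{Tu,Sm}. For a finitely generated module $P$ over the local ring of $R_\F$ at $\n_\F$, let $\phi_e(P)$ be either $\len(F^e_*P/I_\F\cdot F^e_*P)$ or $\frk(F^e_*P)$. In both cases $\phi_e(P)=\len(P/J_eP)$ for a subfunctor $J_e$ of the identity. In the second case, $J_eP$ consists of the elements that every homomorphism $F^e_*P\to R_\F$ sends into $\n_\F$. There is a constant $b$ such that $J_eP\supset\n_\F^{bp^e}P$. So a homomorphism $P\to P'$ with cokernel $Q$ gives
$$\phi_e(P')\leqslant\phi_e(P)+\len(Q/\n_\F^{bp^e}Q).$$

For each $P\in\{N,N_1,\ldots,N_n\}$ choose homomorphisms $R^{\rk P}\to P$ and $P\to R^{\rk P}$ with torsion cokernels. By generic freeness, we may assume that the Hilbert--Samuel functions of these cokernels do not change under reduction. Hence
$$|\phi_e(P_\F)-\rk P\cdot\phi_e(R_\F)|\leqslant C_1p^{e(d-1)}.$$
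Theorem \ref{Thm:decomp} gives $\phi_{e+1}(N_\F)=\sum_i m_i(p)\phi_e(N_{i,\F})$. Together with (\ref{eq:ranks}), this implies
$$\left|\frac{\phi_{e+1}(N_\F)}{p^{(e+1)d}}-\frac{\phi_e(N_\F)}{p^{ed}}\right|\leqslant\frac{C_2}{p^e}.$$
Summing over $e\geqslant1$, we get
$$\left|\rk N\cdot\lim_{e\to\infty}\frac{\phi_e(R_\F)}{p^{ed}}-\sum_i\frac{m_i(p)}{p^d}\,\phi_0(N_{i,\F})\right|\leqslant\frac{2C_2}{p}.$$
Again by generic freeness, we may assume that the numbers $\phi_0(N_{i,\F})$ equal their values in characteristic $0$. So the theorem holds with
$$e_\infty=\frac{1}{\rk N}\sum_i\mu_i\len(N_i/IN_i),\qquad s_\infty=\frac{1}{\rk N}\sum_i\mu_i\frk\big((N_i)_\n\big).\qedhere$$
\end{proof}

\end{document}
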